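\documentclass[leqno,a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\Ph{\widehat{\bf P}}
\def\T{{\mathbb T}}
\def\W{{\mathcal W}}
\def\ex{{\bf e}}
\def\per{{\mathfrak p}}
\def\eps{\varepsilon}
\def\wt{{\rm wt}}
\def\bz{{\bar\zeta}}

\title{\textbf{Scaling limit of random walk bridges\\ on hyperbolic groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the bridge of a finitely supported random walk on an acylindrically hyperbolic group is coded exactly by a Galton--Watson tree whose edge lengths are group elements. Let $p_n$ be the return probability and $\rho$ the spectral radius. We deduce that $n^{3/2}\rho^{-n}p_n$ always has a finite limit, and that the rescaled bridge converges to the Brownian continuum random tree whenever this limit is positive. Together with a theorem of S.~Gou\"ezel, this gives the scaling limit for all symmetric finitely supported walks on non-elementary hyperbolic groups. On cocompact Fuchsian groups, we obtain both the scaling limit and the local limit theorem without symmetry.
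\end{abstract}

\noindent{\bf MSC2010 subject classification:} 60J80, 60F17, 60B15, 20F67

\medskip
\noindent{\bf Key words:} Galton--Watson tree, continuum random tree, random walk bridge, hyperbolic group, local limit theorem, scaling limit

\section{Introduction}

The continuum random tree of D.~Aldous~\cite{aldous} describes large critical Galton--Watson trees with finite variance. G.~Miermont~\cite{miermont} showed that the same limit governs trees with finitely many types, and L.~de Raph\'elis~\cite{raphelis} reached countably many types. In the latter work a single type is retained. Its vertices form a monotype tree, and the other vertices are turned into sterile leaves and edge lengths.

One purpose of that reduction was the study of random walks. The edge local times of a walk on a tree form a branching process with infinitely many types, and E.~A\"id\'ekon and L.~de Raph\'elis~\cite{AR} deduced from this that the trace of the critically biased walk has a Brownian limit. Related results are known for bridges. P.~Bougerol and T.~Jeulin~\cite{BJ} proved that the radial part of a long bridge in a hyperbolic space or a regular tree converges to the Brownian excursion. The whole range converges to the continuum random tree, by A.~Stewart~\cite{stewart} for regular trees and by X.~Chen and G.~Miermont~\cite{CM} for real hyperbolic spaces.

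These proofs rely on cut edges or on radial symmetry. The Cayley graph of a general hyperbolic group has neither, and we are not aware of an earlier scaling limit for the bridge even on a surface group. We will show that an exact branching structure exists all the same, in a much larger class of groups.

This structure also controls return probabilities. The asymptotics $p_n\sim c\rho^nn^{-3/2}$ were proved by S.~Lalley~\cite{lalley} for finitely supported walks on free groups. For symmetric walks they are due to S.~Gou\"ezel and S.~Lalley~\cite{GL} on Fuchsian groups, to S.~Gou\"ezel~\cite{gouezel} on hyperbolic groups, and to M.~Dussaule~\cite{dussaule} on relatively hyperbolic groups under a spectral condition. Other exponents occur on free products~\cite{cartwright,DPT}. We will see that the decay is never slower than $\rho^nn^{-3/2}$, and that this rate forces the Brownian scaling limit.

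\subsection{Random walk bridges}

Let $\Gamma$ be a finitely generated group with identity $e$. Fix a word metric $d$ and put $\|z\|=d(e,z)$. Let $X_n$ be the product of $n$ independent variables of law $\mu$, and set
\[
p_n:=\P(X_n=e),\qquad \rho:=\limsup p_n^{1/n},\qquad \per:=\gcd\{n\ge1:p_n>0\}.
\]
An isometric action is \emph{acylindrical} if for each $r>0$ there are $D,N$ such that, for any two points at distance at least $D$, at most $N$ group elements move both points by at most $r$. Our hypotheses are the following.
\begin{itemize}
\item[$\bf(H_\Gamma)$:] $\Gamma$ is \emph{acylindrically hyperbolic}: it is not virtually cyclic, and it acts acylindrically with unbounded orbits on a geodesic Gromov hyperbolic space.
\item[$\bf(H_\mu)$:] The support of $\mu$ is finite and generates $\Gamma$ as a semigroup.
\end{itemize}
The first one covers non-elementary hyperbolic and relatively hyperbolic groups, mapping class groups of closed surfaces of positive genus, and ${\rm Out}(F_n)$ for $n\ge2$; see~\cite{osin}. The second does not include symmetry.

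Let $\ex$ be the normalised Brownian excursion and, for $s\le t$, let
\[
d_\ex(s,t)=d_\ex(t,s):=\ex_s+\ex_t-2\min_{[s,t]}\ex .
\]
The continuum random tree $\mathcal T_\ex$ is the quotient of $[0,1]$ by this pseudo-metric, with the image of Lebesgue measure.

\begin{theorem}\label{th:main}
Assume $\bf(H_\Gamma)$ and $\bf(H_\mu)$, and let $n\to\infty$ along multiples of $\per$.
\begin{itemize}
\item[\rm(i)] The limit $c_\mu:=\lim n^{3/2}\rho^{-n}p_n$ exists and is finite.
\item[\rm(ii)] If $c_\mu>0$, there is $\lambda_\mu\in(0,\infty)$ such that, under $\P(\cdot\mid X_n=e)$,
\[
\Big(\frac{d(X_{\lfloor ns\rfloor},X_{\lfloor nt\rfloor})}{\lambda_\mu\sqrt n}\Big)_{s,t\in[0,1]}\Longrightarrow\big(d_\ex(s,t)\big)_{s,t\in[0,1]}
\]
for the uniform topology.
\item[\rm(iii)] If $c_\mu>0$, the range of the bridge, with the metric $d/(\lambda_\mu\sqrt n)$ and the normalised occupation measure, converges in law to $\mathcal T_\ex$ for the Gromov--Hausdorff--Prokhorov topology.
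\end{itemize}
\end{theorem}

\noindent In particular $p_n=O(\rho^nn^{-3/2})$ on all these groups. The case $c_\mu=0$ does occur, for instance for some walks on $\mathbb Z^5*\mathbb Z^5$~\cite{cartwright}.

\subsection{Hyperbolic groups}

Known estimates on the Green function show that $c_\mu>0$ in the following cases.

\begin{theorem}\label{th:hyp}
Let $\mu$ satisfy $\bf(H_\mu)$. Then $p_n\sim c_\mu\rho^nn^{-3/2}$ with $c_\mu>0$, and the bridge converges to the continuum random tree as in Theorem~\ref{th:main}, if either
\begin{itemize}
\item[\rm(a)] $\Gamma$ is a non-elementary hyperbolic group and $\mu$ is symmetric; or
\item[\rm(b)] $\Gamma$ is a cocompact Fuchsian group; or
\item[\rm(c)] $\Gamma$ is a non-elementary relatively hyperbolic group, and $\mu$ is symmetric, aperiodic and not spectrally degenerate in the sense of~\cite{dussaule}.
\end{itemize}
\end{theorem}

\noindent In (a) and (c) the asymptotics of $p_n$ are those of~\cite{gouezel,dussaule}, and we use them as an input; our contribution is the scaling limit. In (b), for non-symmetric $\mu$, the method of~\cite{gouezel} gives only averaged asymptotics of $p_n$. We do not decide whether $c_\mu>0$ for non-symmetric walks on all hyperbolic groups, or for walks on mapping class groups.

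\subsection{Reduction of loops to leafed Galton--Watson trees}\label{s:red}

We assume $\bf(H_\Gamma)$ and $\bf(H_\mu)$ from now on, and use three facts.
\begin{itemize}
\item $\Gamma$ has a non-elementary acylindrical action on a connected graph $(Q,d_Q)$ which is quasi-isometric to a tree~\cite{bala}.
\item There is a map $\pi$ from $Q$ to a real tree which changes distances by at most an additive constant~\cite{kerr}. It is not equivariant.
\item The action has a loxodromic element $g$. The stabiliser $E(g)$ of its pair of endpoints is virtually cyclic, and any $h\notin E(g)$ sends this pair to a disjoint pair~\cite{DGO,osin}.
\end{itemize}
Let $\Gamma_0$ be the finite index subgroup formed by the possible values of the $X_{\per n}$. We take $g,h\in\Gamma_0$ with $h\notin E(g)$, and fix $o\in Q$. Let $\delta\ge1$ be an upper bound for
\begin{itemize}
\item the additive constant of $\pi$;
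\item $d_Q(o,zo)$, when $z=h$ or $\|z\|\le1$;
\item the Gromov products $(g^io\,|\,g^{-j}o)_o$ and $(g^{\pm i}o\,|\,h^{\pm1}g^{\pm j}o)_o$, for $i,j\ge0$ and all signs.
\end{itemize}
We write $O(\delta)$ for a quantity bounded by an absolute multiple of $\delta$. Let $b$ be a power of $g$ and $K:=d_Q(o,bo)$. We take $K$ so large that all terms $O(\delta)$ below are less than $K/1000$, and that
\begin{equation}\label{eq:acyl}
\begin{minipage}{0.85\textwidth}
if $d_Q(p,q)\ge K/10$, the number of elements moving both $p$ and $q$ by $O(\delta)$ is bounded by a constant.
\end{minipage}
\end{equation}

\paragraph{Gates.} Fix a geodesic from $b^{-1}o$ to $o$. For $y\in\Gamma$, the \emph{gate} $y$ is its translate by $y$. It runs from $y^-:=yb^{-1}o$ to $y^+:=yo$, and $y(\alpha)$ is its point at distance $\alpha K$ from $y^-$. We set
\[
\varphi_y(p):=(p\,|\,y^+)_{y^-}/K\in[0,1],\qquad \Omega:=\{z\in\Gamma:\varphi_e(zo)\ge0.9\}.
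\]
Thus $\varphi_y(p)$ locates the projection of $p$ on the gate. The gate $y$ is \emph{live from} $p$ if some path of $Q$ joins $p$ to $y^-$ and avoids the closed ball of radius $K/100$ around $y(0.1)$. It is \emph{live} if it is live from $e^-$. Put $b_1:=b$ and $b_2:=hb$. For every $x$, the gates $xb_1$ and $xb_2$ start within $\delta$ of $xo$.

\paragraph{Words.} Take a multiple $m$ of $\per$, large enough for $\mu^{*m}$ to charge $e$, $b_1^{\pm1}$ and $b_2^{\pm1}$. Our alphabet has one \emph{ordinary} letter for each element of the support of $\mu^{*m}$, called its value. It also has four \emph{special} letters $a_1,a_2,\bar a_1,\bar a_2$, with values $b_1,b_2,b_1^{-1},b_2^{-1}$. Special letters get a small weight $\eps$. Ordinary letters get positive weights, chosen so that the total weight of the letters of value $z$ is $\mu^{*m}(z)$. The walk $(X_{mn})_n$ is then a product of independent letters.

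A word $w=w_1\cdots w_n$ has length $|w|=n$, and its weight $\wt(w)$ is the product of the weights of its letters. Its \emph{positions} $x_0=e,x_1,\dots,x_n$ are the products of the values of its first letters. Its value is $x_n$, and it is a \emph{loop} if $x_n=e$.

\begin{definition}
We define cuts and a set $\W$ of loops together, by induction on the length.
\begin{itemize}
\item A \emph{cut} of $w$ is a factor $w_i\cdots w_j=a_kv\bar a_k$ such that $v\in\W$ and the gate $x_i$ is live. We call $v$ its \emph{content}, and say that it \emph{hides} the times $i,\dots,j-1$.
\item A loop belongs to $\W$ if $x_t\in\Omega$ for every time $t$ that is not hidden.
\end{itemize}
\end{definition}

\noindent The empty word is in $\W$. A \emph{core} is a word with no cut.

\begin{proposition}\label{prop:dec}
Every word is obtained in exactly one way by taking a core and inserting, at each of its times $t$, a finite sequence of factors $a_kv\bar a_k$ with $v\in\W$ and $x_tb_k$ live. The inserted factors are the maximal cuts of the word. The word is in $\W$ if and only if its core is a loop with all positions in $\Omega$.
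\end{proposition}

Let $R:=\rho^{-m}$. Let $T(r)$ and $G_z(r)$, for $z\in\Gamma_0$, be the sums of $\wt(w)r^{|w|}$ over $\W$ and over the words of value $z$. Since $\Gamma$ is non-amenable, $G_z(R)<\infty$ by Guivarc'h's theorem~\cite[Theorem~7.8]{woess}, and hence $T(R)<\infty$. The \emph{Boltzmann law} on either set gives $w$ a probability proportional to $\wt(w)R^{|w|}$.

We will see that one or two of the gates $xb_1,xb_2$ are live, and that both are when $x=e$. Put $\theta:=\eps^2R^2T(R)$. Proposition~\ref{prop:dec} gives the following description of either Boltzmann law.
\begin{equation}\label{eq:geo}
\begin{minipage}{0.85\textwidth}
Given the core, the numbers of maximal cuts at its times are independent geometric variables with ratio $\theta$ or $2\theta$. The contents are independent, with the Boltzmann law on $\W$.
\end{minipage}
\end{equation}
Here $2\theta<1$, as one sees from the empty core.

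A Boltzmann word of $\W$ is therefore coded by a marked Galton--Watson tree $\T$, in which the children of a word are the contents of its maximal cuts. For $u\in\T$, we let
\begin{itemize}
\item $|u|$ be its generation and $N(u)$ its number of children,
\item $\zeta(u)$ be two plus the length of its core,
\item $Y_u\in\Gamma$ be the position at which its word starts.
\end{itemize}
The length of the whole word is $\sum_u\zeta(u)-2$. In the language of~\cite{raphelis}, cuts are the retained type, letters of cores are the sterile leaves, and the increments of $Y$ are the edge lengths.

A general word has the same description, except at the root. The next statement says that this exception is harmless.

\begin{proposition}\label{prop:root}
For $z\in\Gamma_0$, the number of maximal cuts of a Boltzmann word of value $z$ has a finite mean.
\end{proposition}

Gates are inspired by the pivots of~\cite{gouezel2}. The need to turn a coarse nesting property into an exact one also arises in~\cite{BBFS}. Proposition~\ref{prop:root} rests on a variant of the geometric lemmas of~\cite{BS,BE}, which were brought to percolation on hyperbolic and acylindrically hyperbolic groups in~\cite{hutchcroft,CS}. The invariance principle of~\cite{raphelis} does not apply directly to $\T$: we condition on an exact length, our edge lengths are not additive, and they need not satisfy its tail hypothesis.

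Section~\ref{s:2} proves the two propositions, Section~\ref{s:3} proves Theorem~\ref{th:main}, and Section~\ref{s:4} deduces Theorem~\ref{th:hyp}. The appendix contains the geometric lemma. Constants $c,C>0$ may change from line to line.

\section{Proof of Propositions~\ref{prop:dec} and~\ref{prop:root}}\label{s:2}

\subsection{Preliminaries}

The function $K\varphi_y$ is $1$-Lipschitz. The two following properties hold in a tree, and so they hold in $Q$ by applying $\pi$.
\begin{itemize}
\item Along any geodesic, $K\varphi_y$ is monotone up to an error $O(\delta)$.
\item If $\varphi_y(p)+0.01\le\alpha\le\varphi_y(q)-0.01$, every path between $p$ and $q$ passes within $O(\delta)$ of $y(\alpha)$. This remains true if the path makes jumps of size at most $\delta$.
\end{itemize}

\begin{lemma}\label{lem:gates}
Let $x,y,y'\in\Gamma$ and $p\in Q$.
\begin{itemize}
\item[\rm(a)] If $\varphi_y(p)\le0.05$, then $y$ is live from $p$. If $y$ is live from $p$, then $\varphi_y(p)\le0.15$.
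\item[\rm(b)] We have $\min_{k}\varphi_{xb_k}(p)\le0.01$. In particular one of $xb_1,xb_2$ is live. Both $b_1$ and $b_2$ are live.
\item[\rm(c)] If $y'$ is live and $\varphi_{y'}(y^-)\ge0.65$, then $y$ is live if and only if it is live from $y'^-$.
\item[\rm(d)] If $y$ is live from $y'^-$ and $\varphi_{y'}(y^-)\ge0.89$, then $\{\varphi_y\ge0.2\}\subset\{\varphi_{y'}\ge0.7\}$.
\item[\rm(e)] If $y$ and $y'$ are live, one of $\varphi_y(y'^-)$, $\varphi_y(y'^+)$, $\varphi_{y'}(y^-)$ is less than $0.65$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\varphi_y(p)\le0.05$, a geodesic from $p$ to $y^-$ stays in $\{\varphi_y\le0.06\}$ and avoids the ball. If $\varphi_y(p)>0.15$, every path from $p$ to $y^-$ meets the ball.

(b) The gates $xb_1$ and $xb_2$ separate within $O(\delta)$ of their starting points, so $p$ projects within $O(\delta)$ of the start of one of them. The last claim follows from (a) and $(b^{-1}o\,|\,b_ko)_o\le\delta$.

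(c) A geodesic from $e^-$ to $y'^-$ stays in $\{\varphi_{y'}\le0.16\}$. The ball around $y(0.1)$ lies in $\{\varphi_{y'}\ge0.54\}$. So $e^-$ and $y'^-$ are in the same component of the complement of this ball.

(d) Let $\varphi_y(p)\ge0.2$. By (a), a geodesic from $y'^-$ to $p$ passes within $O(\delta)$ of $y(0.17)$, where $\varphi_{y'}\ge0.72$. Monotonicity gives $\varphi_{y'}(p)\ge0.7$.

(e) Suppose not. A geodesic from $e^-$ to $y^-$ stays in $\{\varphi_y\le0.16\}$. Along it $\varphi_{y'}$ goes from at most $0.15$ to at least $0.65$, so it passes within $O(\delta)$ of $y'(0.5)$. But $\varphi_y\ge0.64$ on the whole gate $y'$, a contradiction.
\end{proof}

Part (c) is the reason for working on a quasi-tree and for defining live gates through connected components. It is an equivalence, with no error term.

\subsection{Proof of Proposition~\ref{prop:dec}}

\begin{lemma}\label{lem:nest}
{\rm(i)} All positions $x$ of a word of $\W$ satisfy $\varphi_e(xo)\ge0.7$.

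{\rm(ii)} Two distinct cuts of a word are disjoint, or one lies in the content of the other.
\end{lemma}

\begin{proof}
We prove both claims by induction on the length. Consider two overlapping cuts $w_i\cdots w_j$ and $w_{i'}\cdots w_{j'}$, with $i\le i'$, and put $y=x_i$, $y'=x_{i'}$. By induction, (i) applies to their contents.

If $i=i'$ or $j=j'$, then $y=y'$. The position from which the shorter cut opens, or at which it closes, is then a position of the content of the longer one. Its image in $Q$ is within $\delta$ of $y^-$, which contradicts (i).

If $i<i'<j<j'$, then $x_{i'-1}$ and $x_{i'}$ are positions of the first content, and $x_j=x_{i-1}$ is a position of the second. Hence $\varphi_y(y'^-)$, $\varphi_y(y'^+)$ and $\varphi_{y'}(y^-)$ all exceed $0.65$, which contradicts Lemma~\ref{lem:gates}(e). This proves (ii).

For (i), let $t$ be a hidden time of a word of $\W$. Let $w_i\cdots w_j$ be the maximal cut which hides it, and $y=x_i$. By (ii) the time $i-1$ is not hidden, so $\varphi_e(y^-)\ge0.89$. By induction $\varphi_y(x_to)\ge0.7$. Lemma~\ref{lem:gates}(d) with $y'=e$ concludes.
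\end{proof}

\begin{lemma}\label{lem:del}
Let $w^\circ$ be obtained from $w$ by deleting a cut $\mathcal C$. The cuts of $w^\circ$ correspond exactly to the cuts of $w$ which are not contained in $\mathcal C$. Moreover $w\in\W$ if and only if $w^\circ\in\W$.
\end{lemma}

\begin{proof}
We use induction on $|w|$. The cut $\mathcal C$ has value $e$, so deleting it changes no other position. A factor disjoint from $\mathcal C$ is thus a cut of $w$ if and only if it is a cut of $w^\circ$.

By Lemma~\ref{lem:nest}(ii), it remains to consider a factor $a_kv\bar a_k$ of $w$ which has a live gate $y'$ and is such that $v$ contains $\mathcal C$. It becomes $a_kv^\circ\bar a_k$ in $w^\circ$. Suppose that one of $v,v^\circ$ is in $\W$, and let $y$ be the gate of $\mathcal C$. The position from which $\mathcal C$ opens is visited by both $v$ and $v^\circ$, so $\varphi_{y'}(y^-)\ge0.65$ by Lemma~\ref{lem:nest}(i). By Lemma~\ref{lem:gates}(c), $y$ is live from $y'^-$. This means that $\mathcal C$ is a cut of $v$, viewed as a word on its own. By induction, both $v$ and $v^\circ$ are in $\W$.

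This proves the first claim. It follows that $w$ and $w^\circ$ have the same set of positions at non-hidden times, which gives the second.
\end{proof}

The maximal cuts of a word are disjoint by Lemma~\ref{lem:nest}, and deleting them one by one leaves a core by Lemma~\ref{lem:del}. Conversely, insert factors into a core as in the proposition. Each of them is a cut, and deleting them all leaves no cut. By Lemma~\ref{lem:del} every cut is contained in one of them, so they are the maximal cuts. The same lemma shows that the word is in $\W$ if and only if its core is. \qed

\subsection{Proof of Proposition~\ref{prop:root}}

Let $F_\ell$ be the set of products of $\ell$ factors taken in $\{b_1,b_2\}$. Given a loop with set of positions $A$, call $x\in A$ \emph{free} if $fx^{-1}A\subset\Omega$ for some $f\in F_\ell$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:free}
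We have $F_\ell\subset\Omega$ for all $\ell$. For every $\eta>0$ there is $\ell$ such that every loop of length $n\ge1$ has at most $\eta n$ distinct positions which are not free.
\end{lemma}

Write $G=G_e$, and let $G_n,T_n$ be the coefficients of $G,T$. Set $\Lambda=8G(R)$ and apply the lemma with $\eta=1/(4\Lambda)$. For a loop of length $n$ and $0\le t<n$, let $\nu_t$ be the number of times $0\le t'<n$ with $x_{t'}=x_t$. Separating the times with $\nu_t\le\Lambda$ from the others, we get
\begin{equation}\label{eq:count}
n\le\#\{t<n:x_t\text{ is free}\}+\frac n4+\frac1\Lambda\sum_{t<n}\nu_t .
\end{equation}

Suppose that $e$ is free for a loop $w$, with the element $f$. Spell $f$ with $\ell$ ordinary letters before $w$, and $f^{-1}$ with $\ell$ ordinary letters after it. The new loop has all its positions in $\Omega$, so it belongs to $\W$. The loops of length $n$ for which $e$ is free therefore have total weight at most $CT_{n+2\ell}$.

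Weights are invariant under cyclic rotation. Summing~\eqref{eq:count} over loops thus gives
\[
\frac34\,nG_n\le CnT_{n+2\ell}+\frac n\Lambda\sum_{j=0}^{n}G_jG_{n-j}.
\]
Multiply by $r^{n-1}$ and sum over $n$. The last term contributes $2G(r)G'(r)/\Lambda\le G'(r)/4$. Hence $G'(r)\le CT'(r)$ for $R/2\le r<R$. Appending a fixed word of value $z^{-1}$ shows that $G_z'(r)\le CT'(r)$ as well.

By Proposition~\ref{prop:dec}, $G_z(r)=\sum_w\wt(w)r^{|w|}T(r)^{N(w)}$. Here $w$ ranges over the words of value $z$ whose cuts all have empty content, and $N(w)$ counts these cuts. Differentiating, we find
\[
\sum_w\wt(w)r^{|w|}N(w)T(r)^{N(w)-1}\le G_z'(r)/T'(r)\le C .
\]
Letting $r\uparrow R$ proves the proposition. \qed

\section{Proof of Theorem~\ref{th:main}}\label{s:3}

\subsection{Total length of a forest}

Let $(N,\zeta)$ be the mark of the root of $\T$. Since $\T$ is finite, $\E N\le1$. By~\eqref{eq:geo}, given the core, $N$ is a sum of $\zeta-1$ independent geometric variables with ratios in $\{\theta,2\theta\}$. Therefore $\bz:=\E\zeta<\infty$, and $\E N^2<\infty$ if and only if $\E\zeta^2<\infty$. We distinguish the case
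\begin{itemize}
\item[$\bf(H_c)$:] $\E N=1$ and $\sigma^2:={\bf Var}(N)<\infty$.
\end{itemize}
Let $f_J(n)$ be the probability that $J$ independent Boltzmann words of $\W$ have total length $n$.

\begin{proposition}\label{prop:length}
For all $J,n\ge1$ we have $f_J(n)\le CJn^{-3/2}$. For fixed $J$ we have $n^{3/2}f_J(n)\to J\kappa$, where $\kappa=(\bz/2\pi\sigma^2)^{1/2}$ under $\bf(H_c)$ and $\kappa=0$ otherwise.
\end{proposition}

\begin{proof}
Take independent copies $(N_i,\zeta_i)$ of the mark, with their cores, and put $n'=n+2J$. The cyclic lemma~\cite[Section~6.1]{pitman} gives
\begin{equation}\label{eq:cyc}
f_J(n)=\sum_{k\ge J}\frac Jk\,\P\Big(\sum_{i\le k}N_i=k-J,\ \sum_{i\le k}\zeta_i=n'\Big).
\end{equation}
We will use the following standard remark. If a sum of independent variables is at distance $x$ from its mean, then one of its two halves is at distance at least $x/2$ from its own mean. A point mass of the sum is thus bounded using Chebyshev's inequality for one half and the largest point mass of the other.

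\smallskip
\emph{Upper bound.} Let $\eta_i$ be the conditional mean of $N_i-1$ given the core, so that $|\eta_i|\le C\zeta_i$. Put
\[
k(t):=\max\{k:\zeta_1+\dots+\zeta_k\le t\},\qquad M(t):=\sum_{i\le k(t)}\eta_i .
\]
Given the cores, only $k=k(n')$ can contribute to~\eqref{eq:cyc}. If it does, $\sum_{i\le k}N_i$ is a sum of $n'-k\ge n'/2$ independent geometric variables, with mean $k+M(n')$. When $k\le cn'$ with $c$ small, it equals $k-J$ with probability at most $e^{-cn'}$. Otherwise we apply the remark, together with the Kolmogorov--Rogozin bound $C/\sqrt{n'}$ on point masses. We obtain
\begin{equation}\label{eq:upper}
f_J(n)\le CJn^{-3/2}\,\E\Big[\frac1{1+(M(n')+J)^2/n'}\Big]+Je^{-cn}.
\end{equation}
This proves the first claim.

\smallskip
\emph{The case where $\bf(H_c)$ fails.} By~\eqref{eq:upper}, it suffices to show that $|M(t)|/\sqrt t\to\infty$ in probability. If $\E N<1$, this follows from the law of large numbers. Otherwise $\eta_1$ is centred. It has infinite variance, because the conditional variance of $N$ is at most $C\zeta$.

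For fixed $A$, and uniformly in $s\ge0$,
\begin{equation}\label{eq:osc}
\sup_{0\le x\le A\sqrt t}|M(s+x)-M(s)|=o_\P(\sqrt t).
\end{equation}
Indeed, the term of index $k(s)+1$ is tight, since $\P(\zeta_{k(s)+1}>x)\le\E[\zeta;\zeta>x]$. It is followed by at most $A\sqrt t$ independent centred terms, to which the law of large numbers applies.

Fix $B$, and put $k_0=\lfloor t/2\bz\rfloor$ and $I=\{i\le k_0:\zeta_i\le B\}$. Let $\mathcal G$ be generated by $I$ and by the cores with index outside $I$. With probability tending to one,
\[
M(t)=\sum_{i\le k_0}\eta_i+M'\Big(t-\sum_{i\le k_0}\zeta_i\Big),
\]
where $M'$ is the copy of $M$ built from the indices $i>k_0$. Replacing $\sum_{i\in I}\zeta_i$ by its mean given $\mathcal G$ moves the argument of $M'$ by $O_\P(\sqrt t)$, independently of $M'$. By~\eqref{eq:osc}, this changes the value by $o_\P(\sqrt t)$.

Up to this error, $M(t)$ is therefore the sum of a $\mathcal G$-measurable variable and of $\sum_{i\in I}(\eta_i-\E[\eta_i\mid\mathcal G])$. Given $\mathcal G$, the latter is asymptotically Gaussian with variance $V_Bt$, where
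\[
V_B=\P(\zeta\le B)\,{\bf Var}(\eta_1\mid\zeta_1\le B)/2\bz\longrightarrow\infty\qquad(B\to\infty).
\]
So $\limsup_t\P(|M(t)|\le A\sqrt t)\le CA/\sqrt{V_B}$ for all large $B$, as required.

\smallskip
\emph{The case where $\bf(H_c)$ holds.} The pair $(N,\zeta)$ has a finite covariance matrix. It takes the values $(0,2)$ and $(1,2)$, from the empty core, and $(0,3)$, from the ordinary letter of value $e$. So it is strongly aperiodic on $\mathbb Z^2$, and the local central limit theorem applies.

By the remark, the probability in~\eqref{eq:cyc} is at most $C/(k+(n'-k\bz)^2)$. The terms with $|k-n/\bz|>A\sqrt n$ therefore contribute at most $(C/A+o(1))Jn^{-3/2}$. The other terms form a Riemann sum for a Gaussian integral in the second coordinate. Letting $A\to\infty$ gives
\[
f_J(n)\sim\frac{J\bz}{n}\cdot\frac1{\bz}\cdot\Big(\frac{2\pi\sigma^2n}{\bz}\Big)^{-1/2}=J\kappa n^{-3/2}.\qedhere
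\]
\end{proof}

\subsection{Spatial scaling}

In this subsection and the next we assume $\bf(H_c)$. Let $\T_n$ be the tree of a Boltzmann word of $\W$ conditioned to have length $n$. Let $u_1,\dots,u_k$ be its vertices in lexicographic order, and $d_\T$ its graph distance. Our goal is the following comparison.

\begin{proposition}\label{prop:space}
There is $\lambda\in(0,\infty)$ such that
\[
\max_{u,v\in\T_n}|d(Y_u,Y_v)-\lambda d_\T(u,v)|=o_\P(\sqrt n).
\]
\end{proposition}

\subsubsection{Estimates on the conditioned tree}

The last proof shows that $k=n/\bz+O_\P(\sqrt n)$. Given $k$, the marks of $u_1,\dots,u_k$ are a cyclic shift of $k$ independent marks conditioned on the event in~\eqref{eq:cyc}, with $J=1$. If $|k-n/\bz|\le A\sqrt n$, the local central limit theorem shows that each half of this conditioned sequence has a density at most $C(A)$ with respect to independent marks.

Laws of large numbers therefore carry over to $\T_n$. In probability, the empirical law of the $N(u_i)$ converges to that of $N$, and so does its second moment. Moreover
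\begin{equation}\label{eq:lln}
\max_iN(u_i)=o_\P(\sqrt n),\qquad \max_{j\le k}\Big|\sum_{i<j}\zeta(u_i)-j\bz\Big|=o_\P(n).
\end{equation}

Given its degree sequence, $\T_n$ is a uniform plane tree. We use the theorem of N.~Broutin and J.-F.~Marckert~\cite{BM} on such trees. Suppose that the empirical degree law converges, with its second moment, to a law of mean one and variance $\sigma^2\in(0,\infty)$, and that the largest degree is $o(\sqrt k)$. Then the height process and the \L ukasiewicz path, rescaled by $k$ in time and $\sqrt k$ in space, converge jointly and uniformly to $(2\ex/\sigma,\sigma\ex)$. In particular,
\begin{equation}\label{eq:BM}
\Big(k^{-1/2}d_\T(u_{\lceil ks\rceil\vee1},u_{\lceil kt\rceil\vee1})\Big)_{s,t\in[0,1]}\Longrightarrow\frac2\sigma\,d_\ex .
\end{equation}

Let $D(u,v)$ be the sum of $\zeta$ over the path from $u$ to $v$, endpoints included. Clearly $d(Y_u,Y_v)\le CD(u,v)$ and $N\le\sum$ of the same order, in the following precise sense.

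\begin{lemma}\label{lem:lip}
Uniformly in $u,v\in\T_n$, both $D(u,v)$ and the sum of $N$ over the path from $u$ to $v$ are at most $Cd_\T(u,v)+o_\P(\sqrt n)$.
\end{lemma}

\begin{proof}
We start with $N$, arguing as one does for looptrees~\cite{KR}. The sum of $N$ over the strict ancestors of $u$ is $|u|+W(u)+W^*(u)$. Here $W$ and $W^*$ count the children lying to the right and to the left of the ancestral line. They are the \L ukasiewicz paths of $\T_n$ and of its mirror image. By~\cite{BM}, this sum is $(1+\sigma^2)|u|+o_\P(\sqrt n)$, uniformly in $u$. Taking differences and using~\eqref{eq:lln} proves the claim for $N$.

Let $\xi:=(\zeta-C_1N)_+$. By~\eqref{eq:geo}, if $C_1$ is large then $\P(\xi>0\mid\zeta)\le Ce^{-c\zeta}$. Hence $\E[(N+1)e^{c\xi}]<\infty$ for some $c>0$. In the unconditioned tree, consider the ancestral segments $[v,u]$ with $|u|\le n$ on which $\sum\xi>C_2(|u|-|v|+\log n)$. Each generation has mean size one. So the expected number of these segments is at most
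\[
(n+1)\sum_{j\ge0}\E[Ne^{c\xi}]^j\,\E[e^{c\xi}]\,e^{-cC_2(j+\log n)},
\]
which is at most $n^{-2}$ if $C_2$ is large. Since $f_1(n)\sim\kappa n^{-3/2}$, with high probability $\T_n$ has no such segment. We conclude with $\zeta\le C_1N+\xi$.
\end{proof}

\subsubsection{Two independent spines}

Bias the root of $\T$ by $N$, and choose one of its children $u$ uniformly. Let $Z_j$ and $Z'_j$ be two independent random walks on $\Gamma$ whose steps have the law of $Y_u$. A step has the form $xb_1$ or $xb_2$ with $x\in\Omega$, and its gate is live. It equals each of $b_1,b_2$ with positive probability. Its mean norm is at most $C\E[N\zeta]<\infty$. By Kingman's theorem, $\|Z_j\|/j$ converges almost surely to a constant $\lambda<\infty$.

\begin{lemma}\label{lem:spines}
We have $\lambda>0$. For every $\beta\in\Gamma$, almost surely,
\[
d(Z_j,\beta Z'_{j'})=\lambda(j+j')+o(j+j')\qquad\text{as }j+j'\to\infty .
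\]
\end{lemma}

\begin{proof}
The gate $Z_i$ is live from $Z_{i-1}^-$, and $\varphi_{Z_{i-1}}(Z_i^-)\ge0.89$. By Lemma~\ref{lem:gates}(c) and induction, all the gates $Z_i$, $i\ge1$, are live. By Lemma~\ref{lem:gates}(d),
\begin{equation}\label{eq:chain}
\{\varphi_{Z_i}\ge0.2\}\subset\{\varphi_{Z_{i-1}}\ge0.7\}.
\end{equation}
A geodesic from $e^-$ to a point of $\{\varphi_{Z_j}\ge0.2\}$ thus passes successively near $Z_i(0.3)$ and $Z_i(0.6)$ for $1\le i<j$. So this set is at distance at least $cj-C$ from $o$. It follows that $\lambda>0$, and that $Z_jo$ converges to a point of $\partial Q$. The same holds for $Z'$.

Condition on $Z'$ and put $q_{j'}=\beta Z'_{j'}o$. We claim that almost surely there is $i_0$ such that
\begin{equation}\label{eq:behind}
\varphi_{Z_i}(q_{j'})<0.2\qquad\text{for all }i\ge i_0\text{ and all }j'.
\end{equation}
Since $(q_{j'})$ converges to a boundary point, its projections on any fixed gate eventually agree up to $O(\delta)$. By Lemma~\ref{lem:gates}(b), one of the gates $Z_ib_1,Z_ib_2$ therefore has $\varphi(q_{j'})<0.2$ for all large $j'$. At each step $Z_{i+1}$ is that gate with probability bounded below, so this happens at some step. By~\eqref{eq:chain} the property passes to all later gates. The finitely many remaining points $q_{j'}$ eventually leave $\{\varphi_{Z_i}\ge0.2\}$, since these sets go to infinity. This proves~\eqref{eq:behind}.

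The upper bound in the lemma is the triangle inequality. For the lower bound we use an acylindricity argument of the kind found in~\cite{MS}. Put $n_*=j+j'$ and fix $\eta>0$. If $j\le2\eta n_*$, the triangle inequality gives the lower bound $\lambda(1-4\eta)n_*-o(n_*)$.

Otherwise, take a word geodesic from $\beta Z'_{j'}$ to $Z_j$. For large $n_*$ it has length at most $Cn_*$. Its image in $Q$ makes jumps of size at most $\delta$. By~\eqref{eq:chain} and~\eqref{eq:behind}, it passes within $O(\delta)$ of
\[
Z_{i_0}(0.3),\ Z_{i_0}(0.6),\ Z_{i_0+1}(0.3),\ \dots,\ Z_j(0.6),
\]
in this order. For some $i\le i_0+\eta n_*$, it must go from $Z_i(0.3)$ to $Z_i(0.6)$ in at most $C/\eta$ steps. So the geodesic contains points $z$ and $z\gamma$ with $\|\gamma\|\le C/\eta$, such that $Z_i^{-1}zo$ and $Z_i^{-1}z\gamma o$ are within $O(\delta)$ of $e(0.3)$ and $e(0.6)$.

For each $\gamma$, \eqref{eq:acyl} leaves finitely many possibilities for $Z_i^{-1}z$. Thus $d(z,Z_i)$ is bounded in terms of $\eta$, and $\|z\|\le\lambda\eta n_*+o(n_*)$. Since $z$ lies on the geodesic,
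\[
d(Z_j,\beta Z'_{j'})\ge\|Z_j\|+\|\beta Z'_{j'}\|-2\|z\|\ge\lambda(1-2\eta)n_*-o(n_*).\qedhere
\]
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:space}}

Let $U,V$ be independent uniform vertices of $\T_n$, and fix $\eta>0$. We first show that the event
\[
\mathcal B:=\{|d(Y_U,Y_V)-\lambda d_\T(U,V)|>\eta\sqrt n\}
\]
has probability tending to $0$.

Call \emph{spine} the set of strict ancestors of $U$ or $V$. By~\eqref{eq:BM} and Lemma~\ref{lem:lip}, the following hold with probability close to one when $A$ and then $n$ are large: $k\ge n/2\bz$; neither of $U,V$ is an ancestor of the other; and the sum of $\zeta+2N$ over the spine is at most $A\sqrt n$. Call this event $\mathcal A$.

Let $j_0$ be the generation of the last common ancestor, and $j_1,j_2\ge1$ its distances to $U,V$. We sum over pairs of vertices in the unconditioned tree, using the many-to-two formula. For given $j_0,j_1,j_2$, this sum has total mass $\E[N(N-1)]=\sigma^2$. After normalisation it gives a law $\Ph$ under which the marks on the spine are independent. The common ancestor is biased by $N(N-1)$, and the other spine vertices are biased by $N$. Under $\Ph$,
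\[
d(Y_U,Y_V)\text{ has the law of }d(Z_{j_1-1},\beta Z'_{j_2-1}),
\]
where $\beta$ is independent of $Z,Z'$ and has a fixed law.

The $J$ subtrees attached to the spine, including those of $U$ and $V$, are independent copies of $\T$. On $\mathcal A$ we have $J\le A\sqrt n$, and their total length must take a prescribed value which is at least $n/2$. By Proposition~\ref{prop:length}, this has probability at most $CA/n$. Hence
\[
\P(\mathcal A\cap\mathcal B)\le\frac{C}{n^2f_1(n)}\sum_{j_0,j_1,j_2\le A\sqrt n}\frac An\,\Ph(\mathcal B)
\le CA^4\max_{j_1,j_2\le A\sqrt n}\Ph(\mathcal B).
\]
This tends to $0$ by Lemma~\ref{lem:spines}. So $\P(\mathcal B)\to0$.

It remains to pass to all pairs. By~\eqref{eq:BM} and Lemma~\ref{lem:lip}, for small $\eta'>0$ the following holds with probability close to one: moving the indices of $u$ and $v$ by at most $\eta'k$ changes $d(Y_u,Y_v)-\lambda d_\T(u,v)$ by at most $\eta\sqrt n$. On this event, one pair with error above $2\eta\sqrt n$ produces a proportion at least $\eta'^2$ of pairs with error above $\eta\sqrt n$. This has vanishing probability by the first part. \qed

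\subsection{Time scaling}

\begin{proposition}\label{prop:time}
Let $(x_t)$ be the positions of a Boltzmann word of $\W$ conditioned to have length $n$. Then, for the uniform topology,
\[
\big(n^{-1/2}d(x_{\lfloor ns\rfloor},x_{\lfloor nt\rfloor})\big)_{s,t\in[0,1]}\Longrightarrow\frac{2\lambda}{\sigma\sqrt{\bz}}\,d_\ex .
\]
\end{proposition}

\begin{proof}
Let $\tau_j$ be the time at which the word of $u_j$ starts. An earlier vertex $u_i$ contributes exactly $\zeta(u_i)$ letters before this time if it is not an ancestor of $u_j$, and at most $\zeta(u_i)$ letters if it is. By Lemma~\ref{lem:lip} and~\eqref{eq:BM}, the ancestors contribute $O_\P(\sqrt n)$. So~\eqref{eq:lln} gives $\max_j|\tau_j-j\bz|=o_\P(n)$.

Between $\tau_j$ and $\tau_{j+1}$, only letters belonging to the vertices on the path from $u_j$ to $u_{j+1}$ are read. During this time $d(x_t,Y_{u_j})\le CD(u_j,u_{j+1})$, which is $o_\P(\sqrt n)$ uniformly in $j$, by Lemma~\ref{lem:lip} and~\eqref{eq:BM}. After $\tau_k$ the same holds with the root in place of $u_{j+1}$. The claim now follows from Proposition~\ref{prop:space}, \eqref{eq:BM} and $k/n\to1/\bz$.
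\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{th:main}}

\noindent{\it Proof of} (i). We no longer assume $\bf(H_c)$. Take a Boltzmann word of value $z\in\Gamma_0$. Let $N_0$ be its number of maximal cuts, and $L_0$ its length once their contents are erased. By Proposition~\ref{prop:root} and~\eqref{eq:geo}, both have a finite mean. Again by~\eqref{eq:geo},
\begin{equation}\label{eq:root}
R^n\,\P(X_{mn}=z)=G_z(R)\,\E[f_{N_0}(n-L_0)].
\end{equation}

On $\{L_0\le n/2\}$, Proposition~\ref{prop:length} and dominated convergence give the contribution $(\kappa\E N_0+o(1))n^{-3/2}$ to the expectation. For small $c$, the event $\{L_0>n/2,\ N_0\le cn\}$ has exponentially small probability by~\eqref{eq:geo}. Finally $\sup_jf_J(j)\le CJ^{-1/2}$ by the Kolmogorov--Rogozin inequality. So the event $\{L_0>n/2,\ N_0>cn\}$ contributes at most
\[
Cn^{-1/2}\,\P(L_0>n/2)=o(n^{-3/2}).
\]
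Therefore $n^{3/2}R^n\P(X_{mn}=z)$ has a finite limit, which is positive exactly when $\bf(H_c)$ holds.

If $j<m$ is a multiple of $\per$, then $p_{mn+j}=\sum_z\P(X_{mn}=z)\mu^{*j}(z^{-1})$ is a finite sum over $z\in\Gamma_0$. So $n^{3/2}\rho^{-n}p_n$ converges along each class modulo $m$ contained in $\per\mathbb N$. The whole construction can also be carried out with $m+\per$ in place of $m$. Within $\per\mathbb N$, each class modulo $m$ has an infinite intersection with each class modulo $m+\per$. All the limits thus coincide. This proves (i), and shows that $c_\mu>0$ if and only if $\bf(H_c)$ holds.

\medskip
\noindent{\it Proof of} (ii) {\it and} (iii). Let $c_\mu>0$. Consider the bridge of length $mn+j$, and condition on $X_{mn}$, which takes boundedly many values $z$. Observed every $m$ steps, the bridge is given by a Boltzmann word of value $z$ conditioned to have length $n$.

The analysis of~\eqref{eq:root} shows that $(N_0,L_0)$ is tight under this conditioning. Since $f_J(n)\sim Jf_1(n)\sim J\kappa n^{-3/2}$, one of the contents has length $n-O_\P(1)$. Given its length, it has the law considered in Proposition~\ref{prop:time}. The other letters, and the steps between multiples of $m$, change times and distances by $O_\P(1)$. This proves (ii), with
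\[
\lambda_\mu=\frac{2\lambda}{\sigma\sqrt{m\bz}}.
\]

For (iii), use Skorokhod's representation in (ii), and match $X_{\lfloor nt\rfloor}$ with the class of $t$ in $\mathcal T_\ex$. The distortion of this correspondence tends to $0$, and a uniform $t$ couples the two measures on it. \qed

\section{An application of Theorem~\ref{th:main} to hyperbolic groups}\label{s:4}

We prove Theorem~\ref{th:hyp}. The groups in its statement satisfy $\bf(H_\Gamma)$~\cite{osin}, so we only have to check that $c_\mu>0$.

In case (a), the main theorem of~\cite{gouezel} states that $p_n\sim c\rho^nn^{-3/2}$ along multiples of the period, with $c>0$. In case (c), this is the main theorem of~\cite{dussaule}.

In case (b), we use that every measure satisfying $\bf(H_\mu)$ on a cocompact Fuchsian group satisfies Ancona's inequalities uniformly up to the spectral radius~\cite[Appendix~A]{gouezel}. By~\cite[Theorem~3.1]{gouezel}, which does not require symmetry, there is then $c>0$ such that
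\begin{equation}\label{eq:green}
\sum_nnp_nr^{n-1}\sim\frac{c}{\sqrt{\rho^{-1}-r}}\qquad\text{as }r\uparrow\rho^{-1}.
\end{equation}
If $c_\mu$ were zero, we would have $n\rho^{-n}p_n=o(n^{-1/2})$. The left-hand side of~\eqref{eq:green} would then be $o((\rho^{-1}-r)^{-1/2})$, a contradiction. \qed

\medskip
The last argument applies to any walk satisfying our hypotheses. On an acylindrically hyperbolic group, a lower bound of the order in~\eqref{eq:green}, even along a sequence of values of $r$, implies both the local limit theorem and the convergence to the continuum random tree.

\appendix
\section{Appendix}

We prove Lemma~\ref{lem:free}. Let $f=b_{k_1}\cdots b_{k_\ell}$ with $\ell\ge2$, and let $x\in\Gamma$. Run backwards through the gates
\[
x,\quad xb_{k_\ell}^{-1},\quad xb_{k_\ell}^{-1}b_{k_{\ell-1}}^{-1},\quad\dots,\quad xf^{-1}.
\]
Each has length $K$. By the choice of $\delta$, the gap and the backtracking at each junction are $O(\delta)$, and the two possible continuations at a junction separate within $O(\delta)$. Looking at the images under $\pi$, we get two consequences.

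First, this broken line stays within $O(\delta)$ of a geodesic, uniformly in $\ell$. In particular $\varphi_{xf^{-1}}(xo)\ge0.99$, which shows that $f\in\Omega$. The same argument applies to shorter products.

Second, for fixed $x$, the $2^\ell$ points $v(x,f):=(xf^{-1})(0.95)$ are at mutual distance at least $K/20$.

Now take a loop of length $n$, with set of positions $A$. Let $\mathcal H$ be the subtree spanned by the points $\pi(xo)$, $x\in A$, rooted at $\pi(o)$. Letters have bounded displacement, so $\mathcal H$ has total length at most $Cn$. It therefore has a $\delta$-dense subset $\mathcal N$ with at most $Cn$ points. Here and below, $C$ does not depend on $\ell$.

Suppose that $x\in A$ is not free. For each $f\in F_\ell$ there is $z\in A$ with $\varphi_{xf^{-1}}(zo)<0.9$. A geodesic from $xo$ to $zo$ then passes within $O(\delta)$ of $v(x,f)$. So $\pi(v(x,f))$ is within $O(\delta)$ of a point of $\mathcal N$, and different $f$ give different points.

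The gates $xb_1^{-1}$ and $xb_2^{-1}$, run backwards, separate within $O(\delta)$ of their ends. So $o$ projects within $O(\delta)$ of $y^+$ for one of them, say $y$. We keep the $2^{\ell-1}$ elements $f$ whose broken line uses this gate, and we associate with $x$ the corresponding points of $\mathcal N$. For each such point $v$, the segment of $\mathcal H$ from the root to $v$ passes within $O(\delta)$ of $\pi(y^+)$ and then of $\pi(y^-)$. Both passages occur within distance $2\ell K$ of $v$.

Conversely, fix $v\in\mathcal N$. Up to errors $O(\delta)$, there are at most $C\ell$ possibilities for the pair $(y^+,y^-)$. By~\eqref{eq:acyl}, there are at most $C\ell$ possibilities for $y$, and hence for $x\in\{yb_1,yb_2\}$. Counting the pairs $(x,v)$ in both ways gives
\[
2^{\ell-1}\,\#\{x\in A:x\text{ is not free}\}\le C\ell n .
\]
It remains to take $\ell$ large. \qed

\end{document}
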